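\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\vt}{\vartheta}
\newcommand{\SP}{{\mathbb S^2}}

\title[Overdamped QNM for Kerr]{Overdamped QNM for Kerr black holes\\ and their perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all high frequency quasinormal modes (QNM) of a subextremal Kerr black hole in a sector around the positive real axis. Up to exponentially small errors they are given by a Bohr--Sommerfeld rule, and the number of those with modulus between $1$ and $R$ is $cR^3+\mathcal O(R^2)$. The same holds for all sufficiently small stationary, axisymmetric, analytic perturbations of Kerr, for which the wave equation no longer separates. The proof combines a complex contour winding around the horizon with a convergent normal form for difference operators.
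\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Hitrik and Zworski \cite{HZ} showed that the quasinormal modes (QNM) of Schwarzschild and Schwarzschild--de Sitter black holes form a distorted lattice in a whole sector below the real axis. They deduced that the cubic upper bound of J\'ez\'equel \cite{Je} is sharp, and Stucker \cite{St2} completed the count in the sector for Schwarzschild. These lattices are found by reducing the wave equation to ordinary differential equations using spherical symmetry. A cubic law is conjectured for stationary black holes in general \cite{Ja}. In this paper we obtain the lattice and the cubic law in a sector for every subextremal Kerr black hole, and we show that they survive the loss of separation of variables.

Fix $|a|<M$ and put
\[
b=\sqrt{M^2-a^2},\qquad r_+=M+b,\qquad \Delta=(r-M)^2-b^2,\qquad w=\cos\theta .
\]
In terms of the Boyer--Lindquist coordinates let $t_*=t+(r_+^2+a^2)\int dr/\Delta$ and $\phi_*=\phi+a\int dr/\Delta$. The Kerr metric $g_{M,a}$ is analytic across the future horizon $r=r_+$ in these coordinates. With $W=(1-w^2)\partial_w$ we consider
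\begin{equation}\label{eq:P}
\begin{gathered}
P=-(r^2+a^2w^2)\Box_{g_{M,a}}+Q,\\
Q=q(r,w)\Delta_\SP+\sum_{|\nu|\le2}q_\nu(r,w)\,(r\partial_{t_*})^{\nu_1}(r\partial_r)^{\nu_2}W^{\nu_3}\partial_{\phi_*}^{\nu_4}.
\end{gathered}
\end{equation}
We fix $0<\beta<\frac1{10}$ and a complex neighbourhood $\mathcal W$ of $[-1,1]$, and assume that $q$ and $q_\nu$ are holomorphic and bounded in
\[
\{M+b\cosh\vt:\ |\Im\vt|<3\beta\}\times\mathcal W .
\]
The first factor is a conic neighbourhood of $[r_+,\infty)$. We write $\|Q\|$ for the largest supremum norm of the coefficients. The wave operator of a stationary axisymmetric analytic metric which is close to Kerr in the corresponding sense has the form \eqref{eq:P}, after multiplication by $-(r^2+a^2w^2)$. No Carter constant is assumed.

A QNM with azimuthal number $m\in\mathbb Z$ is a frequency $\omega$ for which $P(e^{-i\omega t_*}v)=0$ has a solution $v\neq0$, $D_{\phi_*}v=mv$, which is analytic across the horizon and outgoing in the sense of complex scaling. The precise definition is in \S\ref{s:def}. We count QNM with multiplicities and sum over $m$.

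\begin{theo}\label{t:1}
Let $|a|<M$. There exist $t_0,\varepsilon_0>0$ such that for $0<t\le t_0$ and $\|Q\|\le\varepsilon_0$,
\[
\big|{\rm QNM}\cap\{\omega:\ 1\le|\omega|\le R,\ |\arg\omega|\le t\}\big|=c(t,Q)R^3+\mathcal O(R^2),\qquad R\to\infty .
\]
For each $t$ we have $c(t,Q)>0$ when $\|Q\|$ is small enough. In particular this is so for the Kerr metric.
\end{theo}

This follows from a description of the individual modes. We say that $\mu_0\in\mathbb R$ is \emph{trapped} if the Kerr metric has a trapped null geodesic with energy $1$ and axial angular momentum $\mu_0$ (case (T) of \S\ref{s:cont}). Such a $\mu_0$ determines a total angular action $L_0\ge|\mu_0|$, see \eqref{eq:L0}. As in \cite{HZ}, an \emph{analytic symbol} is a function $G(\cdot\,;h)$ with
\[
\Big|G-\sum_{p<N}G_ph^p\Big|\le C^{N+1}N!\,h^N\quad\text{for all }N,
\]
where the $G_p$ are holomorphic in a fixed open set.

\begin{theo}\label{t:2}
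Let $|a|<M$ and let $\mu_0$ be trapped. There exist $\delta,\delta',\varepsilon_0,h_0,c>0$ and a polydisc $\mathcal U\subset\mathbb C^2$ centered at $0$ with the following property. If $\|Q\|\le\varepsilon_0$, there is an analytic symbol $G(I,\mu;h)$, $I\in\mathcal U$, $|\mu-\mu_0|<\delta'$, such that for $0<h<h_0$ and $|hm-\mu_0|<\delta'$ the operator $P$ has distinct simple QNM
\begin{equation}\label{eq:BS}
\omega_{n\ell m}=h^{-1}G(I,hm;h)+\mathcal O(e^{-c/h}),\qquad I=\big(h(n+\tfrac12),\,h(\ell+\tfrac12)-L_0\big),
\end{equation}
one for each pair of integers $n\ge0$, $\ell\ge|m|$ with $I\in\mathcal U$. They include all QNM with azimuthal number $m$ in the disc $|h\omega-1|<\delta$. For real $\mu$, the map $\mathcal U\cap\mathbb R^2\ni I\mapsto G_0(I,\mu)\in\mathbb C$ is a diffeomorphism onto its image.

If $\mu_0$ is not trapped, then for suitable $\delta,\delta',\varepsilon_0,h_0$ the same disc contains no QNM with $|hm-\mu_0|<\delta'$.
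\end{theo}

\noindent{\bf Remarks.} 1. The overtone number $n$ ranges up to a fixed multiple of $\ell$. Polar orbits, $\mu_0=0$, and equatorial orbits, $|\mu_0|=L_0$, are included. The linear part of $G$ is given in \eqref{eq:Glin}.

\noindent 2. The angle $t_0$ is small and we make no claim of uniformity as $|a|\to M$. Axial symmetry is essential for our method, since it leaves two degrees of freedom. Neither the count in full discs nor perturbations without symmetry are treated here.

\smallskip
In horizontal strips, the lattice was found by S\'a Barreto--Zworski \cite{SZ} for spherical black holes, and by Dyatlov \cite{D1} for slowly rotating Kerr--de Sitter black holes. Both papers separate variables. For perturbations which do not separate, Dyatlov \cite{D2} proved a Weyl law, of order $R^2$, in the first band of resonances under a pinching condition. Rigorous definitions of Kerr QNM were given by Gajic--Warnick \cite{GW} and Stucker \cite{St1}, and a formal eikonal description by Yang et al.\ \cite{Ya}. We are not aware of a published proof of Theorem \ref{t:1} or \ref{t:2} for $a\neq0$, even when $Q=0$.

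Separability is not needed because the radial frequency at the trapped set is imaginary while the angular one is real, so that there are no small divisors. This observation goes back to Moser \cite{Mo}. In spectral theory it is due to Melin--Sj\"ostrand \cite{MS} and Sj\"ostrand \cite{Sj}, who obtained quantization rules modulo $\mathcal O(h^\infty)$ near a saddle point and near a closed hyperbolic orbit in dimension two. See Graffi--Villegas-Blas \cite{GV} for a convergent quantum normal form with complex frequencies. Our version is exponentially accurate and does not use Fourier integral operators. Analyticity at the horizon was studied by Galkowski--Zworski \cite{GZ} and Petersen--Vasy \cite{PV}, and contours encircling the horizon appear in the physics literature \cite{MN}, \cite{CIM}.

\smallskip
\noindent{\bf Outline of the proof.} In \S\ref{s:cs} we realize QNM as characteristic values of a Fredholm family acting on functions holomorphic in $r$. We then restrict a mode to a contour which comes from complex infinity, crosses the real axis at the trapped radius, goes once around the horizon, and ends at the trapped radius again. The operator is elliptic on this contour away from the trapped set. The monodromy around the horizon makes the mode exponentially small at the end of the contour, so that the end can be cut off.

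In \S\ref{s:alg} we introduce a Banach algebra of difference operators on $\mathbb Z^2$. We show by Newton's method that small perturbations of $h(d_1j_1+d_2j_2)$, $d_1/d_2\notin\mathbb R$, can be diagonalized in it. In \S\ref{s:model} we expand in Hermite functions and, after a change of variables on the sphere, in spherical harmonics. Near the trapped set our operator then belongs to this algebra. The diagonalizing operator is exponentially large, but with a rate smaller than the rate of decay of all errors. A Grushin problem completes the proof in \S\ref{s:proof}.

\section{Complex scaling around the horizon}\label{s:cs}

\subsection{Definition of QNM}\label{s:def}
We use the variable $\vt$ given by $r=M+b\cosh\vt$. Then $\partial_r\Delta\partial_r=\partial_\vt^2+\coth\vt\,\partial_\vt$, and holomorphic functions of $r$ near $r_+$ are even holomorphic functions of $\vt$ near $0$. Let $L^2_m\subset L^2(\SP)$ be the eigenspace $D_{\phi_*}=m$, and put
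\[
\begin{gathered}
K=(r^2+a^2)\omega-am,\qquad K_+=K|_{r=r_+},\qquad e^{iT}=(\tanh(\vt/2))^{-iK_+/b},\\
\mathcal A=-\Delta_\SP-2am\omega+a^2\omega^2(1-w^2).
\end{gathered}
\]
On $L^2_m$-valued functions, $P(\omega)=e^{i\omega t_*}Pe^{-i\omega t_*}$ is given by
\begin{equation}\label{eq:Pom}
\begin{split}
P(\omega)&=e^{-iT}\big(-\partial_r\Delta\partial_r-K^2/\Delta+\mathcal A\big)e^{iT}+Q(\omega)\\
&=-\partial_r\Delta\partial_r+2iK_+\partial_r-(K^2-K_+^2)/\Delta+\mathcal A+Q(\omega).
\end{split}
\end{equation}

Let $S\gg1$, to be fixed in \S\ref{s:cont}. Choose a smooth function $\Upsilon$ with $0\le\Upsilon'\le1$, equal to $2\beta$ on $[-S,\infty)$ and to $-\beta/2$ on $(-\infty,-S-1]$, and put
\[
\mathcal D=\{s+iy:\ -\Upsilon(-s)<y<\Upsilon(s)\}=-\mathcal D .
\]
Let $\mathcal H$ be the space of even holomorphic functions in $L^2(\mathcal D;L^2_m)$, and let $\mathcal H^2$ consist of the $v\in\mathcal H$ with $\partial_\vt^2v,\ \Delta_\SP v,\ r^2v\in\mathcal H$.

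\begin{prop}\label{p:fred}
If $\|Q\|$ is small enough, independently of $m$, then $P(\omega):\mathcal H^2\to\mathcal H$ is a holomorphic family of Fredholm operators of index $0$ for $\omega\ne0$, $|\arg\omega|<\beta/4$.
\end{prop}

\begin{proof}
Put $P_\Lambda=-\partial_\vt^2-\Delta_\SP+\Lambda-b^2\omega^2\cosh^2\vt$, where $\Lambda\gg1+|\omega|^2e^{2S}$. Foliate $\mathcal D$ by the graphs of $\lambda\Upsilon(s)-(1-\lambda)\Upsilon(-s)$, $0<\lambda<1$. On each leaf the terms $\xi^2/\dot\vt^2$, $|\eta|^2$ and $\Lambda-b^2\omega^2\cosh^2\vt$ of the symbol have arguments in $[-\pi+\beta/3,\beta/6]$, and the last one has modulus comparable to $\Lambda+|\omega r|^2$. Thus $P_\Lambda$ is elliptic with a large parameter. It is invertible on the leaf, and
\begin{equation}\label{eq:leaf}
\|Z_1Z_2v\|\le C\|P_\Lambda v\|,\qquad Z_1,Z_2\in\{\partial_\vt,\nabla_\SP,\omega r,\Lambda^{1/2}\},
\end{equation}
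with $C$ independent of $\omega$, $m$, $\Lambda$ and the leaf.

For a right hand side in $\mathcal H$, the solutions on different leaves form one holomorphic function. To see this, expand in spherical harmonics and use variation of parameters with the solutions recessive at the two ends of $\mathcal D$. By Cauchy's theorem the formula does not depend on the leaf. The solution is even by uniqueness. Hence $P_\Lambda:\mathcal H^2\to\mathcal H$ is invertible and \eqref{eq:leaf} holds in $L^2(\mathcal D)$.

Although $\partial_r=(b\sinh\vt)^{-1}\partial_\vt$ is singular at $0$, it preserves even holomorphic functions, and their norms near $0$ are controlled by their norms on a surrounding annulus. So $\|Q(\omega)P_\Lambda^{-1}\|\le C\|Q\|$. Finally $P(\omega)-P_\Lambda-Q(\omega)$ is a sum of a first order operator and a potential of size $\mathcal O(|r|)$, and is compact by Rellich's theorem.
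\end{proof}

The QNM are the $\omega$ at which $P(\omega)$ is not invertible, with the multiplicity of Gohberg--Sigal \cite[\S C.4]{DZ}. We will see that for each $m$ the family is invertible somewhere, so that they form a discrete set. When $Q=0$, the finite dimensional kernel is invariant under $\mathcal A$ and so contains a separated solution. Its radial part is analytic at $r_+$ and decays along $\arg r=\beta$. Conversely, such a radial solution continues to $\mathcal D$. Hence for Kerr we obtain the usual frequencies of Leaver \cite{Le}.

\subsection{The contours}\label{s:cont}
Put $z=h\omega$, $\mu=hm$. From now on $K$ and $K_+$ are evaluated at $(z,\mu)$, so that $e^{iT}=(\tanh(\vt/2))^{-iK_+/bh}$, and $F:=K^2/\Delta$. If $\Gamma\subset\mathcal D\setminus\{0\}$ is a curve with parameter $x$, let
\[
P_\Gamma=h^2e^{iT}P(\omega)e^{-iT}|_\Gamma ,
\]
where $e^{iT}$ is continued along $\Gamma$. For $Q=0$, on the set $\eta_\phi=\mu$ in $T^*(\Gamma\times\SP)$, its principal symbol is
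\begin{equation}\label{eq:p}
p=\xi^2/\dot\vt^2+\mathfrak a-F(\vt),\qquad \mathfrak a=\eta_\theta^2+(az\sin\theta-\mu/\sin\theta)^2 .
\end{equation}
We work with $|\arg z|<\beta/4$ and $(z,\mu)$ near a \emph{base point} $(z_0,\mu_0)$, which is $(1,\mu_0)$, $\mu_0\in\mathbb R$, or $(0,\pm1)$. In the following discussion $(z,\mu)$ is the base point.

If $z_0=1$ then
\begin{equation}\label{eq:Fr}
\begin{gathered}
\partial_rF=\frac{2(r-M)}{\Delta^2}Kk,\qquad k=\frac{2r\Delta}{r-M}-K,\\
k(r_+)=-K_+,\qquad \partial_rk=2(r-M)+\frac{2Mb^2}{(r-M)^2}>0 .
\end{gathered}
\end{equation}
So for $K_+\ne0$, $F$ has exactly one critical point $\vt_0$ on $(0,\infty)$, a nondegenerate minimum. It is the zero of $k$ if $K_+>0$ and the zero of $K$ if $K_+<0$. For $K_+=0$, $F$ is holomorphic at $0$, $F(0)=0$ and $F'>0$ on $(0,\infty)$. We then put $\vt_0=0$. If $\mathfrak a$ vanishes somewhere then $\mu=az\sin^2\theta$ there, and $K=r^2+a^2\cos^2\theta>0$. Hence $F(\vt_0)=0<\min\mathfrak a$ when $K_+\le0$.

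If $z_0=0$ then $\mathfrak a\ge1$ and $F=a^2/\Delta$. We choose $\vt_0$ so large that $|F|<\frac12$ for $\Re\vt\ge\vt_0-1$, except that we put $\vt_0=0$ if $a=0$. With $F_0=F(\vt_0)$, this leaves two cases:
\[
\text{(T)}\quad z_0=1,\ K_+>0,\ F_0\ge\min\mathfrak a;\qquad\qquad \text{(N)}\quad F_0<\min\mathfrak a .
\]

For $K_+\neq0$ we take $\Gamma=\{s+i\psi(s):s\ge-\vt_0\}$, where $\psi$ is smooth, $|\psi'|\le1$, and
\begin{itemize}
\item $\psi$ is even on $[-\vt_0,\vt_0]$ and $\psi(\vt_0)=0$;
\item $K_+\psi'\ge0$ on $[0,\vt_0]$ and $\psi'\ge0$ on $[\vt_0,\infty)$;
\item $|\psi|$ is very small for $s\le S-1$, and $\psi=\beta$ for $s\ge S$;
\item in case (T), $\psi'=1$ near $\vt_0$; in case (N), the zeros of $\psi$ in $s\geq0$ form a short interval around $\vt_0$ on which $F<\min\mathfrak a$.
\end{itemize}
Thus $\Gamma$ passes below $0$ if $K_+>0$ and above $0$ if $K_+<0$, and ends at $-\vt_0$. For $K_+=0$ we take the graph over all of $\mathbb R$ of an odd $\psi$ with the same properties on $[0,\infty)$, and add a small bump near $s=0$ to avoid the origin. We parametrize $\Gamma$ with constant speed, with $x=0$ at $s=\vt_0$.

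The base points $(0,\pm1)$ will dispose of a region $|m|\ge C_0|\omega|$, and we can take $C_0$ larger than all trapped $|\mu_0|$. So among the others we only need $|\mu_0|\le2C_0$, and a single large $S$ serves for all of them.

\begin{lemm}\label{l:ell}
{\rm (i)} Over compact subsets of $\Gamma\setminus\{-\vt_0\}$, the symbol \eqref{eq:p} is elliptic at fibre infinity. It has no zeros in case {\rm (N)}, and in case {\rm (T)} it vanishes only where $x=\xi=0$, $\mathfrak a=F_0$.

{\rm (ii)} If $u$ is $L^2_m$-valued and supported in $|x|\ge X\gg1$, then $\|u\|\le C\|P_\Gamma u\|$, uniformly for $(z,\mu)$ near the base point, $|\arg z|<\beta/4$, and small $h$, $\|Q\|$.
\end{lemm}

\begin{proof}
Since $|\psi'|\le1$ we have $\Re\dot\vt^{-2}\ge0$, which gives ellipticity at fibre infinity. In case (N) it also gives $\Re p>0$ over a neighbourhood of the set where $\psi$ vanishes, over the bump, and over $s\ge\vt_0$ if $z_0=0$.

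At the other points of $\Gamma$ with $s>0$, $s\neq\vt_0$, we claim that $\Im F(s+i\psi)$ has the sign of $\psi F'(s)$. On compact sets this follows from $\Im F(s+iy)=y(F'(s)+\mathcal O(y^2))$, where near $\vt_0$ we use $|\psi|\le|s-\vt_0|$ and $F''(\vt_0)>0$. Near a pole at $0$, the function $1/F$ is even, real, and has a nondegenerate minimum, so $\Im(1/F)$ has the sign of $sy$. For $s\ge S-1$, $\Im F=\frac14b^2e^{2s}(\sin2y+\mathcal O(|y|e^{-s}))$. This proves the claim.

By the choice of $\psi$, the number $\Im\dot\vt^{-2}$ is zero or has the sign opposite to $\Im F$. Hence $\Im p\ne0$ at these points. If $K_+\ne0$, then at $s=0$ we have $F<0$ and $\psi'=0$, so $p>0$. The points with $s<0$ are handled by symmetry. In case (T), at $s=\vt_0$, $p=-i|\dot\vt|^{-2}\xi^2+\mathfrak a-F_0$. This proves (i).

For $|x|\ge X$ the potential is $-z^2r^2+\mathcal O(|r|^{-1})(|zr|^2+\mu^2)$, and $\arg r=\beta+o(1)$. Since $\|h\nabla_\SP u\|\ge|\mu|\|u\|$, integration by parts gives
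\[
\Re e^{i(\frac\pi2-\beta)}\langle P_\Gamma u,u\rangle\ge c\big(\|hD_xu\|^2+\|h\nabla_\SP u\|^2+\|zru\|^2\big)\ge c'\|u\|^2 .\qedhere
\]
\end{proof}

We combine (ii) with the semiclassical elliptic estimate on the compact part of $\Gamma$, applied to the system $(P_\Gamma,\,hD_{\phi_*}-\mu)$; see \cite[Chapters 4 and 14]{Z}. For $u$ vanishing in a fixed neighbourhood of the endpoint, this gives
\begin{equation}\label{eq:ell}
\|u\|\le C\|P_\Gamma u\|+C\|\mathcal Xu\| .
\end{equation}
In case (N), $\mathcal X=0$, provided that $(z,\mu)$ is close enough to the base point and $\|Q\|,h$ are small. In case (T), $\mathcal X$ is a compactly microlocalized pseudodifferential operator, elliptic on the zeros of the principal symbol of $P_\Gamma$ in $\{\eta_\phi=\mu\}$.

\subsection{Cutting off the end of the contour}
Let $\mathcal N_d$ be the complex neighbourhood of radius $d$ of $\{\vt_0\}\times\SP$.

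\begin{lemm}\label{l:cut}
Suppose that $K_+\ne0$ at the base point. There is $c_*>0$ such that for every small $d>0$ there is $\chi_0\in C^\infty(\Gamma)$, equal to $0$ near the endpoint and to $1$ at distance more than $d$ from it, with the following property. Let $(z,\mu)$ be near the base point and let $\|Q\|,h$ be small. If $v\in\mathcal H^2$ and $\mathsf f=h^2e^{iT}P(\omega)v$ extends holomorphically to $\mathcal N_d$, then $u=\chi_0e^{iT}v$ satisfies
\[
\|P_\Gamma u-\chi_0\mathsf f\|\le e^{-c_*/h}\big(\|u\|+\sup_{\mathcal N_d}|\mathsf f|\big).
\]
\end{lemm}

\begin{proof}
Let $u_0=e^{iT}v$. Along $\Gamma$, from $\vt_0$ to $-\vt_0$, the argument of $\tanh(\vt/2)$ changes by $-\pi\operatorname{sgn}K_+$. Since $v$ is even,
\begin{equation}\label{eq:mono}
u_0(-\vt)=\mathcal M\,u_0(\vt)\ \text{ for $\vt$ near $\vt_0$},\qquad |\mathcal M|=e^{-\pi|\Re K_+|/bh}\le e^{-2c_*/h},
\end{equation}
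which defines $c_*$.

We next bound $u_0$ in a complex neighbourhood of $\vt_0$. Near that point $\Gamma$ is a straight segment. Introduce two real variables and put $U=e^{(y_1+iy_2)/h}u_0$. In $h^{-2}P_\Gamma$ replace the factors $h^{-1}$ in $\omega=z/h$, $m=\mu/h$ by $\partial_{y_1}$, and add $C(D_{y_1}^2+D_{y_2}^2)$, which annihilates $U$. For large $C$ the resulting operator is uniformly elliptic. Its coefficients are independent of $h$ and are holomorphic and bounded in a fixed complex neighbourhood. It maps $U$ to $h^{-2}e^{(y_1+iy_2)/h}\mathsf f$.

We apply the interior analytic estimate for elliptic equations \cite[Theorem 7.5.1 and its proof]{Ho} in $|y|<d$, $|\vt-\vt_0|<d$. It gives $d_1\in(0,d)$ such that
\[
\sup_{|\vt-\vt_0|\le d_1}\|u_0(\vt)\|_{H^2(\SP)}\le Ch^{-2}e^{2d/h}\Big(\|u_0\|_{L^2(\Gamma\cap\{|\vt-\vt_0|<d\})}+\sup_{\mathcal N_d}|\mathsf f|\Big).
\]
Take $2d<c_*$ and let $\chi_0=1$ at distance more than $d_1/2$ from the endpoint. The last estimate and \eqref{eq:mono} then bound $[P_\Gamma,\chi_0]u_0$ as required.
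\end{proof}

\begin{prop}\label{p:free}
In case {\rm (N)} there are no QNM with $(h\omega,hm)$ near the base point and $|\arg\omega|<\beta/4$, if $h$ and $\|Q\|$ are small.
\end{prop}

\begin{proof}
Let $P(\omega)v=0$. Apply \eqref{eq:ell} to $\chi_0e^{iT}v$ and use Lemma \ref{l:cut} if $K_+\neq0$, or apply it to $e^{iT}v$ if $K_+=0$. It shows that $v$ vanishes on an arc, so that $v=0$.
\end{proof}

\section{Analytic symbols on a lattice}\label{s:alg}

\subsection{An algebra of difference operators}
Fix $\kappa>0$ and an integer $A\ge1$. The constants in this section do not depend on $A$. For $k\in\mathbb Z^2$ put $\bar k=(Ak_1,k_2)$ and $|k|=A|k_1|+|k_2|$. For $J\in\mathbb C^2$ put $|J|=\max(|J_1|,|J_2|)$. For $N\ge0$ and $4\le\sigma\le8$ let
\[
\Omega_{N,\sigma}=\{(J,\hbar)\in\mathbb C^3:\ |J|+N|\hbar|<\sigma,\ |\hbar|<A^{-2}\}.
\]
Let $c_i(J_i,\hbar)$, $i=1,2$, be holomorphic with $|c_i|\le1$ on $\Omega_{0,8}$. We consider ladder operators $B_i^\pm$, commuting for different $i$, with the relations
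\begin{equation}\label{eq:rel}
B_i^\pm\mathsf a(J)=\mathsf a(J\mp\hbar\bar e_i)B_i^\pm,\qquad B_i^+B_i^-=c_i(J),\qquad B_i^-B_i^+=c_i(J+\hbar\bar e_i),
\end{equation}
where $e_1,e_2$ is the standard basis of $\mathbb Z^2$. Write $B^k=\prod_i(B_i^{\operatorname{sgn}k_i})^{|k_i|}$. Then $B^kB^{k'}=\gamma_{kk'}B^{k+k'}$. Here $\gamma_{kk'}$ has, for each $i$ with $k_ik_i'<0$, exactly $\min(|k_i|,|k_i'|)$ factors $c_i(J+\nu\hbar\bar e_i)$ with $|\nu|\le|k_i|$, and no other factors.

Let $\tau$ be a central formal variable. It records the length of a path in the lattice. Our symbols are the series
\[
\mathsf a=\sum_{N\ge0}\sum_{|k|\le N}\mathsf a_{Nk}(J,\hbar)\,\tau^NB^k,\qquad
\|\mathsf a\|_\sigma=\sum_{N,k}e^{\kappa\sigma N}\sup_{\Omega_{N,\sigma}}|\mathsf a_{Nk}|<\infty,
\]
with $\mathsf a_{Nk}$ holomorphic in $\Omega_{N,\sigma}$. The coefficient of a product of two terms is
\begin{equation}\label{eq:prod}
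\mathsf a_{Nk}(J)\,\mathsf b_{N'k'}(J-\hbar\bar k)\,\gamma_{kk'}(J).
\end{equation}
It is holomorphic in $\Omega_{N+N',\sigma}$, and $|\gamma_{kk'}|\le1$ there. So we obtain a Banach algebra. We write $\mathsf a^0$ for the sum of the terms with $k=0$, and call $\mathsf a$ \emph{diagonal} if $\mathsf a=\mathsf a^0$. Commutators vanish at $\hbar=0$, and we put $\ad_{\mathsf a}\mathsf b=\hbar^{-1}[\mathsf a,\mathsf b]$.

\begin{lemm}\label{l:ad}
For $0<\delta'\le\delta\le1$ and $4\le\sigma-\delta'<\sigma+\delta\le8$,
\[
\|\ad_{\mathsf a}\mathsf b\|_{\sigma-\delta'}\le C\delta^{-2}(\delta')^{-1}\|\mathsf a\|_{\sigma+\delta}\|\mathsf b\|_\sigma .
\]
\end{lemm}

\begin{proof}
Compare \eqref{eq:prod} with the product in the opposite order, on $\Omega_{N+N',\sigma-\delta'}$. By Cauchy's estimates, removing the shift in $\mathsf b_{N'k'}$ costs $|\hbar|N/\delta'$ times the suprema, and removing the shift in $\mathsf a_{Nk}$ costs $|\hbar|N'/\delta$. The functions $\gamma_{kk'}$ and $\gamma_{k'k}$ have the same number, at most $\min(N,N')$, of factors, and their arguments differ by at most $(N+N')|\hbar|$. Thus $|\gamma_{kk'}-\gamma_{k'k}|\le2|\hbar|NN'/\delta$. It remains to use $Ne^{-\kappa\delta N}\le C/\delta$ and $N'e^{-\kappa\delta'N'}\le C/\delta'$.
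\end{proof}

We may also fix a real $0<\hbar<A^{-2}$ and restrict the coefficients to $|J|<4-N\hbar$, dropping the terms with $N\ge4/\hbar$. This gives a Banach algebra $\mathfrak A_\hbar$, whose norm we denote by $\|\cdot\|$.

\subsection{The normal form}

\begin{prop}\label{p:kam}
Let $d_1,d_2\in\mathbb C$ satisfy $|d_1k_1+d_2k_2|\ge\nu_0(|k_1|+|k_2|)$ for $k\in\mathbb Z^2$, where $\nu_0>0$, and put $\mathsf D=d_1J_1/A+d_2J_2$. There are $c_0,C>0$, depending only on $\kappa$ and $\nu_0$, with the following property. If
\[
A\big(\|\mathsf V^0\|_8+\|\mathsf V\|_8^2\big)\le c_0,
\]
then there is a diagonal $\mathsf E$ with $\|\mathsf E-\mathsf D-\mathsf V^0\|_4\le C\|\mathsf V\|_8^2$, and for each real $0<\hbar<A^{-2}$ there is an invertible $\mathsf U\in\mathfrak A_\hbar$ with
\[
\mathsf U(\mathsf D+\mathsf V)=\mathsf E\mathsf U,\qquad \|\mathsf U^{\pm1}\|\le e^{C\|\mathsf V\|_8/\hbar}.
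\]
If $\mathsf V$ depends holomorphically on parameters, so do $\mathsf E$ and $\mathsf U$.
\end{prop}

\begin{proof}
We describe one step. Consider $\mathsf D+\mathsf g+\mathsf V$, where $\mathsf g$ is diagonal and
\begin{equation}\label{eq:grad}
A\|\partial_{J_1}\mathsf g\|_\sigma+\|\partial_{J_2}\mathsf g\|_\sigma\le\nu_0/2 .
\end{equation}
Put $\mathsf g^{[k]}=\hbar^{-1}(\mathsf g(J)-\mathsf g(J-\hbar\bar k))$ and
\[
\mathsf G=\sum_{N}\sum_{0<|k|\le N}\mathsf V_{Nk}\,\tau^N\big(d_1k_1+d_2k_2+\mathsf g^{[k]}\big)^{-1}B^k ,
\]
where the inverse is a geometric series. When $|k|\le N$, the coefficient of $\tau^{N'}$ in $\mathsf g^{[k]}$ is holomorphic in $\Omega_{N+N',\sigma}$. By \eqref{eq:grad}, the weighted sum of the suprema of these coefficients is at most $\frac12\nu_0(|k_1|+|k_2|)$. Hence $\|\mathsf G\|_\sigma\le2\nu_0^{-1}\|\mathsf V\|_\sigma$, and \eqref{eq:rel} gives $\ad_{\mathsf G}(\mathsf D+\mathsf g)=\mathsf V^0-\mathsf V$. Therefore
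\[
\begin{gathered}
e^{\ad_{\mathsf G}}(\mathsf D+\mathsf g+\mathsf V)=\mathsf D+(\mathsf g+\mathsf V^0)+\mathsf V_+,\\
\mathsf V_+=\sum_{j\ge1}\Big(\frac{\ad_{\mathsf G}^j\mathsf V}{j!}-\frac{\ad^j_{\mathsf G}(\mathsf V-\mathsf V^0)}{(j+1)!}\Big).
\end{gathered}
\]
Lemma \ref{l:ad} with $\delta'=\delta/j$ gives $\|\ad^j_{\mathsf G}\mathsf b\|_{\sigma-2\delta}\le(Cj\delta^{-3}\|\mathsf G\|_\sigma)^j\|\mathsf b\|_\sigma$. So if $\delta^{-3}\|\mathsf V\|_\sigma$ is small, then $\|\mathsf V_+\|_{\sigma-2\delta}\le C\delta^{-3}\|\mathsf V\|_\sigma^2$.

We iterate, starting from $\mathsf g_0=0$, $\mathsf V_0=\mathsf V$, $\sigma_0=8$, with $\delta_\nu=2^{-\nu}$ and $\sigma_{\nu+1}=\sigma_\nu-2\delta_\nu>4$. The norms $\eta_\nu=\|\mathsf V_\nu\|_{\sigma_\nu}$ satisfy $\eta_{\nu+1}\le C8^\nu\eta_\nu^2$. Hence $\eta_\nu\le C16^{-\nu}\eta_0^2$ for $\nu\ge1$, if $c_0$ is small. By Cauchy's estimates, the left hand side of \eqref{eq:grad} never exceeds $CA(\|\mathsf V^0\|_8+\eta_0^2)$, so the iteration continues indefinitely. We put $\mathsf E=\mathsf D+\sum_\nu\mathsf V_\nu^0$. In $\mathfrak A_\hbar$, the map $e^{\ad_{\mathsf G}}$ is conjugation by $e^{\mathsf G/\hbar}$, and we put $\mathsf U=\lim e^{\mathsf G_\nu/\hbar}\cdots e^{\mathsf G_0/\hbar}$.
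\end{proof}

Diagonal elements give rise to analytic symbols in the following way. Suppose that $\mathsf a_N$ is holomorphic for $|\hbar|<\min(1/N,A^{-2})$ and $|\mathsf a_N|\le Ce^{-4\kappa N}$. Then
\begin{equation}\label{eq:anas}
\sum_{N\le1/2\hbar}\mathsf a_N(\hbar)\quad\text{is an analytic symbol, with coefficients}\quad\sum_N\partial_\hbar^p\mathsf a_N(0)/p!\,.
\end{equation}
This follows from Cauchy's estimates and $\sum_NN^pe^{-4\kappa N}\le C^{p+1}p!$.

\subsection{Action on sequences}
Let $\hbar>0$, and suppose that to each $j$ in a subset of $\mathbb Z^2$ we assign $J(j)\in\mathbb R^2$, with $J(j+k)=J(j)+\hbar\bar k$. Suppose that $B_i^\pm$ act on sequences as weighted shifts, with weights at most $1$, and satisfy \eqref{eq:rel} in the region $|J|<4$. For $\mathsf a\in\mathfrak A_\hbar$ put
\[
(\Op(\mathsf a)y)_j=\sum_{N:\ |J(j)|+N\hbar<4}\ \sum_k\mathsf a_{Nk}(J(j),\hbar)\,(B^ky)_j .
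\]
Then $\|\Op(\mathsf a)y\|_\infty\le\|\mathsf a\|\|y\|_\infty$, and for $|J(j)|\le3$,
\begin{gather}
\big|\big((\Op(\mathsf a)\Op(\mathsf b)-\Op(\mathsf{ab}))y\big)_j\big|\le e^{-4\kappa/\hbar}\|\mathsf a\|\|\mathsf b\|\|y\|_\infty,\label{eq:op1}\\
|(\Op(\mathsf a)y)_j|\le\|\mathsf a\|\Big(\max_{|J(j')-J(j)|\le1}|y_{j'}|+e^{-4\kappa/\hbar}\|y\|_\infty\Big).\label{eq:op2}
\end{gather}
Indeed, by \eqref{eq:prod} only terms with $(N+N')\hbar\ge1$ contribute to \eqref{eq:op1}. A term of degree $N$ moves $J$ by at most $N\hbar$, which gives \eqref{eq:op2}.

\section{The operator near the trapped set}\label{s:model}

We now fix a base point $(1,\mu_0)$ in case (T). Let $r_0=r(\vt_0)$ and $\alpha=(F''(\vt_0)/2)^{1/2}$. We choose the speed of $\Gamma$ so that $\vt=\vt_0+e^{i\pi/4}\alpha^{-1/2}x$ near $x=0$.

\subsection{A change of variables on the sphere}
Put
\[
\Theta(w)=F_0(1-w^2)-(a(1-w^2)-\mu_0)^2 .
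\]
By \eqref{eq:Fr}, $K=2r\Delta/(r-M)$ at $r_0$. Hence the derivative of $\Theta$ with respect to $1-w^2\in[0,1]$ is at least
\[
F_0+2a\mu_0-2a^2=2r_0^2+4Mr_0\Delta(r_0)/(r_0-M)^2>0 .
\]
Also $\Theta(\pm1)=-\mu_0^2$, and (T) says that $\Theta\ge0$ somewhere on $[-1,1]$. So $\Theta$ is $w_1^2-w^2$ times a positive polynomial, for some $w_1\in[0,1]$. We define
\begin{equation}\label{eq:L0}
L_0=|\mu_0|+\frac1\pi\int_{-w_1}^{w_1}\frac{\sqrt{\Theta(w)}}{1-w^2}\,dw>0,\qquad \tilde w_1=(1-\mu_0^2/L_0^2)^{1/2}.
\end{equation}
The next lemma is a Liouville transformation of the kind used for uniform asymptotics of special functions.

\begin{lemm}\label{l:liou}
There is an odd analytic diffeomorphism $w\mapsto\tilde w$ of $[-1,1]$, with $w_1\mapsto\tilde w_1$, such that
\begin{equation}\label{eq:liou}
\frac{\Theta(w)}{(1-w^2)^2}\,dw^2=\frac{L_0^2(1-\tilde w^2)-\mu_0^2}{(1-\tilde w^2)^2}\,d\tilde w^2 .
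\end{equation}
\end{lemm}

\begin{proof}
For $0\le w\le1$, define $\tilde w$ by equating the integrals of the square roots of the absolute values of the two sides, taken from $w_1$ and $\tilde w_1$ respectively. The integrals over $[-w_1,w_1]$ and $[-\tilde w_1,\tilde w_1]$ both equal $\pi(L_0-|\mu_0|)$, so $0\mapsto0$ and the map extends as an odd function. Near $w_1$, both integrals are nonvanishing analytic functions times the same power of the distance to the turning point. The power is $\frac32$ if $0<w_1<1$, it is $2$ if $w_1=0$, and it is $\frac12$ if $w_1=1$. If $w_1<1$, then near $1$ both integrals are $-\frac12|\mu_0|$ times the logarithm of the distance to $1$, plus an analytic function. In each case the map is analytic with nonzero derivative.
\end{proof}

The map $(w,\phi_*)\mapsto(\tilde w,\phi_*)$ is an analytic diffeomorphism of $\SP$. Let
\[
L=h(-\tilde\Delta_\SP+\tfrac14)^{1/2},\qquad f=(1-w^2)(\partial_w\tilde w)^2/(1-\tilde w^2)>0,
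\]
where $\tilde\Delta_\SP$ is the Laplacian in the new coordinates. On $L^2_m$ we have $-\Delta_\SP=-\partial_w(1-w^2)\partial_w+m^2/(1-w^2)$, and $f=\partial_w\tilde w$ at the poles. Hence $\Delta_\SP-f\tilde\Delta_\SP$ is a combination of $m^2$ and $(1-\tilde w^2)\partial_{\tilde w}$ with analytic coefficients. By \eqref{eq:liou}, at $z=1$,
\begin{equation}\label{eq:ang}
h^2\mathcal A-F_0=f\,(L^2-L_0^2)+\mathcal O(\mu-\mu_0)+\mathcal O(h),
\end{equation}
where the remainders have analytic coefficients. We also put
\[
\Xi=-f^{-1}\partial_zp|_{x=0}=2f^{-1}\Big(\frac{(r_0^2+a^2)K(r_0)}{\Delta(r_0)}-a\big(a(1-w^2)-\mu_0\big)\Big).
\]
For $|w|\le w_1$ we have $|a(1-w^2)-\mu_0|\le\sqrt{F_0}=K/\sqrt\Delta$, and $|a|\sqrt\Delta<r_0^2+a^2$. So $\Xi>0$ there.

From now on we use only the new coordinates and write $w$ for $\tilde w$ and $W=(1-w^2)\partial_w$. We put
\[
\langle\varphi\rangle=\frac1{2\pi}\int_0^{2\pi}\varphi(\tilde w_1\cos y)\,dy,\qquad d_1=-2i\alpha\langle f^{-1}\rangle,\qquad d_2=2L_0 .
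\]
Then $\langle\Xi\rangle>0$, and $d_1,d_2$ satisfy the hypothesis of Proposition \ref{p:kam}.

\subsection{Reduction to a difference operator}
Let $\mathfrak h_n$ be the normalized eigenfunctions of $(hD_x)^2+x^2$, and let $Y_{\ell m}$ be the spherical harmonics. For $j=(n,\ell)$, $n\ge0$, $\ell\ge|m|$, put $\mathbf e_j=\mathfrak h_nY_{\ell m}$. These are joint eigenfunctions of
\[
I_1=\tfrac12((hD_x)^2+x^2),\qquad I_2=L-L_0,
\]
with the eigenvalues appearing in \eqref{eq:BS}. A function $u$ on $\Gamma\times\SP$ which vanishes near the endpoint is extended by zero, and $u_j=\langle u,\mathbf e_j\rangle$.

By \eqref{eq:p} and \eqref{eq:ang}, after moving derivatives to the left,
\begin{equation}\label{eq:dec}
f^{-1}P_\Gamma=L^2-L_0^2-2i\alpha I_1f^{-1}-(z-1)\Xi+\sum_\nu Z_\nu\,\varphi_\nu(x,w).
\end{equation}
The sum is finite. Each $Z_\nu$ is $L^2$ or a product of at most two of the operators $hD_x$, $hW$. The $\varphi_\nu$ are smooth, are $\mathcal O(e^{C|x|})$, and are polynomials in $z,\mu,h$. For $x$ near $0$ and $w$ near $[-1,1]$, each $\varphi_\nu$ is a bounded holomorphic function times one of
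\begin{equation}\label{eq:small}
x^3,\quad x(z-1),\quad (z-1)^2,\quad \mu-\mu_0,\quad h,\quad \|Q\| .
\end{equation}
We fix $\kappa>0$ so small that all these functions of $w$ are holomorphic and bounded inside the ellipse with foci $\pm1$ and sum of semi-axes $e^{10\kappa}$.

The remaining parameters are chosen in this order: a large integer $A$, then a small $\rho>0$, and then $h$ small. We put
\begin{equation}\label{eq:par}
\begin{gathered}
J=(AI_1/\rho,\ I_2/\rho),\qquad \hbar=h/\rho,\qquad \zeta=(z-1)/\rho,\\
|\zeta|<A^{-3/2},\qquad |\mu-\mu_0|<\rho A^{-2},\qquad \|Q\|\le\rho A^{-2}.
\end{gathered}
\end{equation}
Below, $c$ and $C$ do not depend on $A$ or $\rho$. A quantity is called \emph{negligible} if it is $\mathcal O(e^{-c/\hbar})$ for such a $c>0$. For large $A$, a negligible quantity stays negligible after multiplication by $\exp(CA^{-1/2}/\hbar)$ or by a power of $h$.

Near its zeros, the symbol of $P_\Gamma$ on $\{\eta_\phi=\mu\}$ has modulus at least $c(I_1+|I_2|)-C\rho A^{-3/2}$. By Lemma \ref{l:ell} it is therefore elliptic outside $|J|\le\frac12$. Taking for $\mathcal X$ a cut-off function of $J$ in \eqref{eq:ell}, we obtain
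\begin{equation}\label{eq:ellT}
\|u\|\le C_{A,\rho}\Big(\|P_\Gamma u\|+h^{-1}\max_{|J(j)|\le1}|u_j|\Big).
\end{equation}

Cauchy's estimate on the circle of radius $\sqrt n$, applied to the generating function of the Hermite polynomials, gives $|\mathfrak h_n(x)e^{x^2/2h}|\le h^{-1/4}\exp(\sqrt{2n/h}\,|x|+n/2)$. Hence for $hn\le4\rho/A$ and $x\in\mathbb C$,
\begin{equation}\label{eq:herm}
|\mathfrak h_n(x)e^{x^2/2h}|\le h^{-1/4}\exp\big(CA^{-1/2}(\rho+|x|^2)/h\big).
\end{equation}

We now specify the ladder operators. We let $B_1^\pm$ be the radial creation and annihilation operators, normalized by $c_1=(J_1-A\hbar/2)/9$. Then $x$ and $hD_x$ are given by the symbols
\[
\mathsf x=3(\rho/2A)^{1/2}\tau^A(B_1^++B_1^-),\qquad 3i(\rho/2A)^{1/2}\tau^A(B_1^+-B_1^-),
\]
whose norms are $\mathcal O_A(\rho^{1/2})$. On the sphere,
\[
wY_{\ell m}=C_{\ell+1}^{1/2}Y_{\ell+1,m}+C_\ell^{1/2}Y_{\ell-1,m},\qquad C_\ell=\frac{(h\ell)^2-\mu^2}{4(h\ell)^2-h^2}.
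\]
Substituting $h\ell=L_0+\rho J_2-h/2$, we see that $C_\ell=\tilde w_1^2/4+\mathcal O(\rho)$ is holomorphic on $\Omega_{0,8}$.

If $\tilde w_1>0$, let $B_2^\pm$ be the plain shifts in $\ell$, with $c_2=1$. The region $|J|<8$ then does not reach $\ell=|m|$, and $C_\ell^{1/2}$ is holomorphic. If $\tilde w_1=0$, let $c_2=C_\ell/(C\rho)$, $B_2^-Y_{\ell m}=c_2^{1/2}Y_{\ell-1,m}$ and $B_2^+=(B_2^-)^*$. In both cases $w$ is given by a symbol $\mathsf w$, homogeneous of degree one in $\tau$, with
\[
\|\mathsf w-\mathsf w_0\|_8=\mathcal O(\rho^{1/2}),\qquad \mathsf w_0=\tfrac12\tilde w_1\tau(B_2^++B_2^-).
\]
Since $hW=hw-(2h)^{-1}[L^2,w]$, the operator $hW$ is also given by a symbol of degree one and bounded norm.

\begin{prop}\label{p:sym}
There is a symbol $\mathsf H=\mathsf D+\mathsf V$, with $\mathsf D=d_1J_1/A+d_2J_2$, depending holomorphically on $(z,\mu)$ in \eqref{eq:par}, such that
\[
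\|\mathsf V\|_8\le CA^{-1},\qquad \|\mathsf V^0+\zeta\langle\Xi\rangle\|_8\le CA^{-2},
\]
and such that $(\rho^{-1}f^{-1}P_\Gamma u)_j-(\Op(\mathsf H)u)_j$ is negligible for $|J(j)|\le3$ and $\|u\|\le1$.
\end{prop}

\begin{proof}
We first construct symbols for functions of $w$. Let $T_p$ and $U_p$ be the Chebyshev polynomials. Define $\mathsf T_0=1$, $\mathsf T_1=\mathsf w$, $\mathsf T_{p+1}=2\mathsf w\mathsf T_p-\tau^2\mathsf T_{p-1}$. This is a symbol for $T_p(w)$, homogeneous of degree $p$. Let $\mathsf T_p'$ and $\mathsf U_p'$ be the homogeneous symbols obtained in this way from $T_p$, $U_p$ and $\mathsf w_0$. Their coefficients are the Fourier coefficients of $T_p(\tilde w_1\cos y)$ and $U_p(\tilde w_1\cos y)$, so their norms are at most $C(p+1)^2e^{8\kappa p}$. The recursion gives
\[
\mathsf T_p-\mathsf T_p'=\mathsf U'_{p-1}(\mathsf w-\mathsf w_0)+2\sum_{i=1}^{p-1}\mathsf U'_{p-1-i}(\mathsf w-\mathsf w_0)\mathsf T_i .
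\]
By induction, for small $\rho$, $\|\mathsf T_p\|_8\le Ce^{9\kappa p}$ and $\|\mathsf T_p-\mathsf T'_p\|_8\le C\rho^{1/2}e^{9\kappa p}$.

If $\varphi=\sum\varphi_pT_p$ is holomorphic and bounded in our ellipse, then $|\varphi_p|\le Ce^{-10\kappa p}\sup|\varphi|$. Let $\hat\varphi_k$ be the Fourier coefficients of $\varphi(\tilde w_1\cos y)$, and put
\begin{equation}\label{eq:phi}
[\varphi]=\sum_{k\in\mathbb Z}\hat\varphi_k\tau^{|k|}B^{(0,k)}+\sum_p\varphi_p(\mathsf T_p-\mathsf T_p').
\end{equation}
The first sum is $\sum\varphi_p\mathsf T'_p$ with the powers of $\tau$ lowered. We have $\|[\varphi]\|_8\le C\sup|\varphi|$ and $[\varphi]^0=\langle\varphi\rangle+\mathcal O(\rho^{1/2})$. For a coefficient $\varphi(x,w)$ in \eqref{eq:dec}, with Taylor series $\sum x^i\varphi^{(i)}(w)$, put $[\varphi]=\sum\mathsf x^i[\varphi^{(i)}]$. This converges for small $\rho$.

Let $\varphi^\flat$ be the polynomial obtained by keeping only $i\le1/(8A\hbar)$ and $p\le1/(8\hbar)$. On the rows $|J(j)|\le\frac72$, the operator $\Op([\varphi^\flat])$ is exactly multiplication by $\varphi^\flat$, and it differs negligibly from $\Op([\varphi])$. Also $\|(\varphi-\varphi^\flat)\mathbf e_j\|$ is negligible for these $j$. Indeed, for $|x|\le\rho^{1/2}$,
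\[
|\varphi-\varphi^\flat|\le C(C\rho^{1/2})^{1/(8A\hbar)}+Ce^{-\kappa/\hbar},
\]
which is negligible once $\rho$ is small depending on $A$. For $|x|\ge\rho^{1/2}$ we use \eqref{eq:herm} and $|\varphi|+|\varphi^\flat|\le C\exp(C|x|(1+\rho/h))$. So $(\varphi u)_j-(\Op([\varphi])u)_j$ is negligible.

We define $\mathsf H$ by replacing every factor in \eqref{eq:dec} by its symbol and dividing by $\rho$. The operators on the left of the coefficients only connect neighbouring rows, so the last statement follows. By \eqref{eq:small}, \eqref{eq:par} and $|\hbar|<A^{-2}$,
\[
\mathsf H=2L_0J_2-2i\alpha A^{-1}J_1[f^{-1}]-\zeta[\Xi]+\mathcal O(A^{-2})+\mathcal O_A(\rho^{1/2}).
\]
Together with \eqref{eq:phi} this gives the bounds on $\mathsf V$.
\end{proof}

\subsection{Holomorphic approximation of Hermite functions}
To produce QNM we need elements of $\mathcal H$ which look like $\mathbf e_j$ on $\Gamma$. At the base point,
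\[
K^2-F_0\Delta=(r-r_0)^2\mathsf q(r),
\]
where $\mathsf q$ is a monic quadratic, positive on $[r_+,\infty)$, whose roots have sum $-2r_0$. At a real root $\Delta\ge0$, so real roots are at most $M-b$. Thus $\mathsf q\neq0$ for $\Re r>M$, and in particular on $r(\mathcal D)$. Let
\[
\Phi=\int_{r_0}^r(r-r_0)\sqrt{\mathsf q}\,\frac{dr}\Delta,\qquad \Psi=e^{i\Phi/h}e^{i(T-T_0)},
\]
where $T_0$ is $T$ at the base point, and $T-T_0$ is normalized to vanish at $\vt_0$. The residues of $\partial_r\Phi$ and $h\partial_rT_0=-K_+/\Delta$ at $r_+$ agree, and $\Phi\sim r$ at infinity. Hence $e^{-iT}\Psi$ times any polynomial in $r$ is even, holomorphic and square integrable in $\mathcal D$.

We have $(\partial_x\Phi)^2=(F-F_0)\dot\vt^2$. By Lemma \ref{l:ell}, $\partial_x\Phi$ is not real for $x\ne0$ before the endpoint. Since $\Phi=\frac i2x^2+\mathcal O(x^3)$, it follows that $\Im\Phi$ increases with $|x|$, and $\Im\Phi\ge cx^2$ on $\Gamma$. Also $h(T-T_0)=\mathcal O(\rho|x|)$.

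\begin{lemm}\label{l:runge}
For $hn\le4\rho/A$ there are polynomials $\pi_n(r)$, depending holomorphically on $z$, such that $\|\Psi\pi_n-\mathfrak h_n\|_{L^2(\Gamma)}$ is negligible. If $d$ is small and $\rho$ is small depending on $d$, then $|\Psi\pi_n|\le e^{Cd/h}$ for $|\vt-\vt_0|\le d$.
\end{lemm}

\begin{proof}
Choose $C_1$ so that $|r-r_0|\le C_1|x|$ near $x=0$. By \eqref{eq:herm}, $|\mathfrak h_n/\Psi|\le\exp(CA^{-1/2}/\hbar)$ in the disc $|r-r_0|\le2C_1\rho^{1/2}$. Let $\pi_n$ be the Taylor polynomial of this quotient at $r_0$, of degree $N=[c_1/\hbar]$, where $c_1>0$ is small. For real $|x|\le\rho^{1/2}$ the error is at most $2^{-N}\exp(CA^{-1/2}/\hbar)$, which is negligible. Everywhere,
\[
|\pi_n|\le2\exp(CA^{-1/2}/\hbar)\max\big(1,|r-r_0|/(C_1\rho^{1/2})\big)^N .
\]
This gives the last statement. On $\Gamma\cap\{|x|\ge\rho^{1/2}\}$ the last factor is at most $\exp(Cc_1x^2/h)$, while $|\Psi|\le e^{-cx^2/h}$. So for small $c_1$, both $\Psi\pi_n$ and $\mathfrak h_n$ have negligible norms there.
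\end{proof}

\section{Proofs of the theorems}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
The last statement is Proposition \ref{p:free}. In the trapped case we apply Proposition \ref{p:kam} to the symbol of Proposition \ref{p:sym}, which is possible for large $A$. We obtain $\mathsf E$ and $\mathsf U$, holomorphic in $(z,\mu)$, with
\begin{equation}\label{eq:E}
\mathsf U\mathsf H=\mathsf E\mathsf U,\qquad \|\mathsf E-\mathsf D+\zeta\langle\Xi\rangle\|_4\le CA^{-2},\qquad \|\mathsf U^{\pm1}\|\le e^{C/A\hbar}.
\end{equation}

\emph{The lattice.} Let $\mathcal U=\{|I_1|,|I_2|<c_2\rho A^{-3/2}\}$, with $c_2$ small. Let $E^{(N)}$ be the sum of the coefficients of $\mathsf E$ of degree at most $N$. By \eqref{eq:E} and Rouch\'e's theorem, for $I\in2\,\mathcal U$ the function $z\mapsto E^{(N)}$ has exactly one zero $G^{(N)}$ in $|\zeta|<\frac12A^{-3/2}$, and $\partial_\zeta E^{(N)}=-\langle\Xi\rangle+\mathcal O(A^{-1/2})$. This zero is holomorphic in $(I,\mu,\hbar)$ for $|\hbar|<\min(1/N,A^{-2})$, and $|G^{(N)}-G^{(N-1)}|\le Ce^{-4\kappa N}$. By \eqref{eq:anas}, $G:=G^{([1/2\hbar])}$ is an analytic symbol. Moreover,
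\begin{equation}\label{eq:Glin}
G=1+\frac{2L_0I_2-2i\alpha\langle f^{-1}\rangle I_1}{\langle\Xi\rangle}+\mathcal O(\rho A^{-2}),
\end{equation}
and the same holds for $G_0$. On $\mathcal U$ the $I$-derivatives of the remainder are $\mathcal O(A^{-1/2})$, so $G_0$ is a diffeomorphism on $\mathcal U\cap\mathbb R^2$.

The operator $\Op(\mathsf E)$ is multiplication by a sequence $E_j(z)$. For $|J(j)|\le2$ it differs negligibly from $E^{([1/2\hbar])}(J(j))$, and \eqref{eq:E} gives
\[
|E_j(z)-E_{j'}(z)|\ge\tfrac12\nu_0\hbar,\qquad j\ne j',\quad |J(j)|,|J(j')|\le2 .
\]
For $I(j)\in\mathcal U$ let $z_j=G(I(j),\mu;h)$ and $D_j=\{|z-z_j|\le c_3h\}$. For small $c_3$ these discs are disjoint, and $|E_{j'}|\ge c\hbar$ on $D_j$ for all $j'\ne j$ with $|J(j')|\le2$. Let $\delta$ be a small multiple of $c_2\rho A^{-3/2}$ and $\delta'=\rho A^{-2}$. If $|z-1|<\delta$ and $z\notin\bigcup D_j$, then $|E_j(z)|\ge c\hbar$ whenever $|J(j)|\le2$.

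\emph{An a priori estimate.} Fix $j_0$ with $I(j_0)\in\mathcal U$, and let $\phi=\Op(\mathsf U^{-1})\delta_{j_0}$, where $\delta_{j_0}$ is the Kronecker sequence. It is supported in $|J|<4$. Put
\[
\mathsf f=\rho f(w)\sum_{j=(n,\ell)}\phi_j\,\Psi\pi_n\,Y_{\ell m},\qquad R_-=h^{-2}e^{-iT}\mathsf f\in\mathcal H .
\]
The function $Y_{\ell m}$ is a polynomial of degree $\mathcal O(1/h)$, so Lemma \ref{l:runge} gives $\sup_{\mathcal N_d}|\mathsf f|\le e^{Cd/h}$. Before choosing $A$ and $\rho$, we fix $d$ in Lemma \ref{l:cut} so that $Cd<c_*/2$.

Suppose that $v\in\mathcal H^2$ and $u_-\in\mathbb C$ satisfy
\begin{equation}\label{eq:gr}
P(z/h)v+u_-R_-=0 .
\end{equation}
Put $u=\chi_0e^{iT}v$, $y=\Op(\mathsf U)u$ and $\mathfrak n=\|u\|+|u_-|$. By Lemmas \ref{l:cut} and \ref{l:runge},
\[
\Big\|\rho^{-1}f^{-1}P_\Gamma u+u_-\sum_j\phi_j\mathbf e_j\Big\|\le e^{-c/\hbar}\mathfrak n .
\]
By Proposition \ref{p:sym}, $\Op(\mathsf H)u+u_-\phi=\mathcal O(e^{-c/\hbar})\mathfrak n$ on the rows $|J|\le3$. We apply $\Op(\mathsf U)$ and use \eqref{eq:op1}, \eqref{eq:op2} and \eqref{eq:E}. This gives
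\begin{equation}\label{eq:key}
E_j(z)\,y_j+u_-(\delta_{j_0})_j=\mathcal O(e^{-c/\hbar})\mathfrak n,\qquad |J(j)|\le2 .
\end{equation}
In the same way, $u=\Op(\mathsf U^{-1})y+\mathcal O(e^{-c/\hbar})\mathfrak n$ on the rows $|J|\le1$. By \eqref{eq:op2} and \eqref{eq:ellT},
\begin{equation}\label{eq:key2}
\mathfrak n\le e^{C/A\hbar}\Big(\max_{|J(j)|\le2}|y_j|+|u_-|\Big).
\end{equation}

\emph{Location of the QNM.} Suppose first that $|z-1|<\delta$, $z\notin\bigcup D_j$, and $u_-=0$, so that $j_0$ plays no role. Then \eqref{eq:key} and \eqref{eq:key2} give $\mathfrak n\le e^{-c/\hbar}\mathfrak n$. So $u=0$, hence $v=0$, and $z/h$ is not a QNM.

For $z\in D_{j_0}$ put $R_+v=y_{j_0}$ and consider
\[
\begin{pmatrix}P(z/h)&R_-\\R_+&0\end{pmatrix}:\mathcal H^2\times\mathbb C\longrightarrow\mathcal H\times\mathbb C .
\]
This is a holomorphic family of Fredholm operators of index $0$. For a solution of \eqref{eq:gr}, the estimate \eqref{eq:key} shows that $u_-+E_{j_0}y_{j_0}$ and all $y_j$ with $j\ne j_0$, $|J(j)|\leq2$, are $\mathcal O(e^{-c/\hbar})\mathfrak n$. Then \eqref{eq:key2} gives
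\[
\mathfrak n\le e^{C/A\hbar}|R_+v|,\qquad u_-=\big(-E_{j_0}(z)+\mathcal O(e^{-c/\hbar})\big)R_+v .
\]
By the first estimate the family is injective, hence invertible. By the second, the lower right entry of its inverse is
\[
E_{-+}(z)=-E_{j_0}(z)+\mathcal O(e^{-c/\hbar}).
\]
The QNM in $h^{-1}D_{j_0}$ correspond, with multiplicities, to the zeros of $E_{-+}$ \cite[\S\S C.1, C.4]{DZ}. By Rouch\'e's theorem there is exactly one, and its distance to $z_{j_0}$ is $\mathcal O(e^{-c\rho/h})$. This proves \eqref{eq:BS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Proposition \ref{p:free} at the base points $(0,\pm1)$, with $h=1/|m|$, shows that there are no QNM with $|\arg\omega|<\beta/4$ and $|m|\ge C_0\max(1,|\omega|)$. For fixed $m$, Theorem \ref{t:2} at $\mu_0=0$ shows that $P(\omega)$ is invertible at some large $\omega$. Hence the counting function $N(R)$ in the theorem is finite.

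By compactness we can partition $[-C_0,C_0]$ into finitely many intervals $\mathcal I$, each contained in a set $|\mu-\mu_0|<\delta'/2$ given by Theorem \ref{t:2}. Let $\delta_*$ and $\varepsilon_0$ be the smallest of the corresponding constants. Put $t_0=\min(\delta_*/4,\beta/8)$, $\lambda=1-t_0$, and
\[
\mathcal R=\{z:\ \lambda<|z|\le1,\ |\arg z|\le t\}\subset\{|z-1|<\delta_*\}.
\]
With $h=1/R$, the difference $N(R)-N(\lambda R)$ counts the QNM with $h\omega\in\mathcal R$. An interval with non-trapped $\mu_0$ contributes nothing. For the others we use \eqref{eq:BS} and $G=G_0+\mathcal O(h)$. The contribution is the number of points of a translate of $h\mathbb Z^3$ in
\[
\{(I,\mu)\in(\mathcal U\cap\mathbb R^2)\times\mathcal I:\ I_1\ge0,\ L_0+I_2\ge|\mu|,\ G_0(I,\mu)\in\mathcal R\},
\]
up to the number of points within $\mathcal O(h)$ of its boundary. Since $(I,\mu)\mapsto(G_0,\mu)$ is a diffeomorphism, the boundary lies in finitely many smooth hypersurfaces. Therefore
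\[
N(R)-N(\lambda R)=c'R^3+\mathcal O(R^2),
\]
where $c'$ is the total volume of these sets. Summing over the scales $\lambda^iR$ gives the theorem, with $c(t,Q)=c'/(1-\lambda^3)$.

Finally, $\mu_0=0$ is trapped, since then $K_+>0$ and $\min\mathfrak a=0$. Given $t$, we repeat the proof of Theorem \ref{t:2} at this point with $\rho<t/2$. For $\|Q\|\le\rho A^{-2}$, it produces at least $c_th^{-3}$ QNM in the disc $|h\omega-1|<t/2$, with $c_t>0$. Hence $c(t,Q)>0$.
\end{proof}

\end{document}
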